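\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sc}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ue}{u^{\varepsilon}}
\newcommand{\bu}{\bar u}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\begin{document}
\title{The effective flux of multidimensional scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
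\maketitle

\begin{abstract}
We consider the entropy solutions of $\p_t\ue+\dv_x[A(x/\e,\ue)]=0$ in any space dimension. We prove that for a generic smooth periodic flux, the homogenized problem is a scalar conservation law $\p_t\bu+\dv_x\bar A(\bu)=0$. The cell problem has exactly one entropy solution $v(\cdot,p)$ with mean $p$, this solution attracts all periodic solutions with the same mean, and $\ue-v(x/\e,\bu)\to0$ in $L^1_{\rm loc}$ without any preparation of the initial data. For nondegenerate polynomial fluxes with a periodic forcing, we solve the cell problem for every smooth forcing with zero mean, and we show that uniqueness can only fail on countably many Lipschitz hypersurfaces.
\end{abstract}

\section{Introduction}

We study the limit as $\e\to0$ of the entropy solution $\ue$ of
\begin{gather}
\p_t\ue+\dv_x\left[A\left(\frac x\e,\ue\right)\right]=0,\qquad t>0,\ x\in\R^N,\label{eq:main}\\
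\ue(0,x)=u_0\left(x,\frac x\e\right).\label{eq:data}
\end{gather}
Here $N\ge1$, and the flux $A=A(y,\xi)$ is a smooth map from $Y\times\R$ to $\R^N$, where $Y=\R^N/\Z^N$. The mean over $Y$ is denoted by $\mean{\cdot}$.

When $N=1$ and $A$ is coercive, the theory of Lions, Papanicolaou and Varadhan \cite{LPV} provides an effective flux and a homogenized conservation law. Correctors and initial layers were studied in \cite{ES,AS}. In higher dimensions, effective equations are known for fluxes with a special structure, see for instance \cite{E,AF}, and in the presence of a viscosity of order $\e$ \cite{Dvisc,Dlayer}. The reference result for general inviscid fluxes is due to Dalibard \cite{D}. She assumes that each $u_0(x,\cdot)$ is an entropy solution of the cell problem
\begin{equation}
\dv_yA(y,v(y))=0\quad\text{in }Y,\label{eq:cell}
\end{equation}
and that $u_0$ lies between two such solutions. She then proves that $\ue$ has a two-scale limit, characterized by a kinetic equation which couples $x$ and $y$.

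Her work leaves three basic questions. Does \eqref{eq:cell} have solutions? Is there an effective flux, given that solutions of \eqref{eq:cell} with the same mean may carry different mean fluxes? And does a nonlinear flux drive arbitrary data towards solutions of \eqref{eq:cell}, as conjectured in \cite[Remark 3]{D}? The last question is well understood for fluxes independent of $y$ \cite{Pdecay}, and \cite{DV} contains a partial result for divergence-free fluxes. For $N\ge2$, we know of no answer to any of the three outside specially structured cases.

We prove that for a generic flux, all three answers are positive in every dimension. The two scales then decouple, and the limit is a scalar conservation law for all initial data of the form \eqref{eq:data}. Some fluxes do have to be excluded, even among the genuinely nonlinear ones (section \ref{sec:remarks}). We first state the results on the cell problem, and then the convergence theorem.

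\subsection{Description of the cell problem}

All entropy solutions in this paper are bounded. A \emph{cell solution} is an entropy solution $v\in L^\infty(Y)$ of \eqref{eq:cell}. We also use the evolution equation
\begin{equation}
\p_\tau u+\dv_yA(y,u)=0,\qquad \tau>0,\ y\in Y.\label{eq:fast}
\end{equation}
Set $a=\p_\xi A$ and $b=-\dv_yA$. A flux may have the following properties.
\begin{itemize}
\item[(B)] \emph{Barriers:} for every $M>0$ there are cell solutions $v^-\le-M$ and $v^+\ge M$.
\item[(NL)] \emph{Nonlinearity:} for all $y\in Y$ and $(\sigma,e)\in(\R\times\R^N)\setminus\{0\}$, the set $\{\xi:\sigma+e\cdot a(y,\xi)=0\}$ is negligible.
\item[(O)] \emph{Order:} if $v,w$ are cell solutions, then $v\le w$ a.e.\ or $w\le v$ a.e.
\item[(R)] \emph{Relaxation:} every bounded entropy solution of \eqref{eq:fast} converges in $L^1(Y)$ to a cell solution as $\tau\to\infty$.
\end{itemize}
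Under (O), a cell solution is determined by its mean.

We use two spaces of fluxes. The first is $\cF=C^\infty(Y\times\R;\R^N)$, with locally uniform convergence of all derivatives. For the second, fix a polynomial map $P:\R\to\R^N$ such that $P_1',\dots,P_N'$ are linearly independent. Then $\cF_P$ is the set of fluxes
$$
A(y,\xi)=P(\xi)+V(y)+W(y,\xi),\qquad V\in C^\infty(Y)^N,\quad W\in\mathcal S(Y\times\R)^N,
$$
where $\mathcal S$ is the Schwartz space, with the Fr\'echet topology of the pairs $(V,W)$. Both spaces are completely metrizable.

\begin{thm}\label{thm:cell}
\begin{enumerate}
\item Existence: every $A\in\cF_P$ satisfies {\rm(B)}. Every flux which satisfies {\rm(B)} and {\rm(NL)} has a cell solution with mean $p$, for each $p\in\R$.
\item Generic uniqueness and relaxation: in $\cF$, and in each space $\cF_P$, there is a dense $G_\delta$ set of fluxes which satisfy {\rm(B)}, {\rm(NL)}, {\rm(O)} and {\rm(R)}.
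\end{enumerate}
\end{thm}

In $\cF$, property (B) is generic because the topology leaves the flux free for large $|\xi|$. In $\cF_P$ the behavior at infinity is prescribed, and (B) has no exceptions.

Property (O) can be achieved by a forcing term alone, and the exceptional forcings have codimension at least one. Let $L^1_0$ be the space of integrable functions on $Y$ with zero mean. By a \emph{Lipschitz hypersurface} we mean a set
$$
\{z+\ell(z)e:\ z\in L^1_0,\ \mean{ze}=0\},
$$
where $e\in L^1_0$ is a nonzero trigonometric polynomial and the real function $\ell$ is Lipschitz for the $L^1$ norm.

\begin{thm}\label{thm:forcing}
For every $A\in\cF$ there is a countable union $\Sigma$ of Lipschitz hypersurfaces with the following property. If $h\in(L^1_0\cap L^\infty)\setminus\Sigma$, then the entropy solutions of $\dv_yA(y,v)=h$ in $Y$ are totally ordered.
\end{thm}

\begin{rem}
A Lipschitz hypersurface is closed and meets each line parallel to $e$ once. Hence $\Sigma$ is meagre among the $C^r$ functions with zero mean, for $0\le r\le\infty$. By Fubini's theorem, it is also avoided almost surely by any random Fourier series whose real coefficients are independent and have densities.
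\end{rem}

\subsection{Convergence results}

Assume (B), (NL) and (O), and let $v(\cdot,p)$ be the cell solution with mean $p$. By (O),
\begin{equation}
v(\cdot,p)\le v(\cdot,q)\quad\text{and}\quad\|v(\cdot,q)-v(\cdot,p)\|_{L^1(Y)}=q-p\qquad\text{for }p\le q.\label{eq:iso}
\end{equation}
Starting from rational values of $p$, we choose a locally bounded Borel version of $v$ which is nondecreasing in $p$ for every $y$. The \emph{effective flux}
$$
\bar A(p)=\mean{A(\cdot,v(\cdot,p))}
$$
is locally Lipschitz by \eqref{eq:iso}. Our main result is the following.

\begin{thm}\label{thm:homog}
Let $A$ satisfy {\rm(B)}, {\rm(NL)}, {\rm(O)} and {\rm(R)}, as a generic flux in $\cF$ or $\cF_P$ does. Let $u_0\in L^\infty(\R^N;C(Y))$ be arbitrary, and set $\bu_0(x)=\mean{u_0(x,\cdot)}$. Let $\bu$ be the entropy solution of
\begin{equation}
\p_t\bu+\dv_x\bar A(\bu)=0,\qquad\bu(0)=\bu_0.\label{eq:eff}
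\end{equation}
Then $\ue$ is bounded uniformly in $\e$ and $t$. As $\e\to0$, it converges weakly-$*$ to $\bu$, and
\begin{equation}
\ue(t,x)-v\left(\frac x\e,\bu(t,x)\right)\longrightarrow0\quad\text{in }L^1_{\rm loc}([0,\infty)\times\R^N).\label{eq:strong}
\end{equation}
Without {\rm(R)}, the same conclusions hold for the prepared data $\ue(0,x)=v(x/\e,\bu_0(x))$, $\bu_0\in L^\infty(\R^N)$.
\end{thm}

The theorem covers data $u_0(x)$ which do not oscillate at all. These are usually ill-prepared, since constants need not solve \eqref{eq:cell}. Moreover, \eqref{eq:strong} involves no mollification of the corrector, in contrast with \cite[Theorem 2]{D}.

\begin{corol}\label{cor:burgers}
Let $P$ be a polynomial map such that $1,P_1',\dots,P_N'$ are linearly independent, for instance the Burgers flux $P_i(\xi)=\xi^{i+1}/(i+1)$. Let $h\in C^\infty(Y)$ have zero mean, and consider
$$
\p_t\ue+\dv_xP(\ue)=\frac1\e\,h\left(\frac x\e\right).
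$$
For every $h$, uniformly bounded data give solutions which are bounded uniformly in $\e$ and $t$, and there are periodic steady states with any prescribed mean. For $h$ outside countably many Lipschitz hypersurfaces, these steady states are unique, and \eqref{eq:eff}--\eqref{eq:strong} hold for prepared data.
\end{corol}

Indeed, if $h=-\dv V$, then $A=P+V$ belongs to $\cF_P$ and satisfies (NL).

\begin{rem}
The proofs use several earlier ideas. The two-scale kinetic approach is that of \cite{D}, and steady states replace Kruzhkov's constants in \cite{ES,AP,D}. Level sets of monotone kinetic functions are the basis of Brenier's formulation \cite{Br}. Theorem \ref{thm:forcing} is an analogue of Ma\~n\'e's generic uniqueness of minimizing measures \cite{Mane} and of its refinement by Bernard \cite{Be}, although there is no variational principle here. The proof of {\rm(R)} starts from the description of $\omega$-limit sets by Dafermos and Slemrod \cite{DS}, and borrows from ergodic theory the idea that time changes destroy eigenvalues. The proof of {\rm(B)} uses Serre's compensated integrability \cite{Se} and a De Giorgi iteration. Such iterations were applied to unforced homogeneous laws in \cite{Si,SS}.
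\end{rem}

Section \ref{sec:kin} contains two lemmas on generalized kinetic solutions. Theorem \ref{thm:homog} is proved in section \ref{sec:conv}. Sections \ref{sec:uniq}, \ref{sec:relax} and \ref{sec:exist}, which do not depend on section \ref{sec:conv}, deal with (O), (R) and (B) respectively. Together they prove Theorems \ref{thm:cell} and \ref{thm:forcing}. Section \ref{sec:remarks} gives examples of exceptional fluxes.

\section{Generalized kinetic solutions on the torus}\label{sec:kin}

\subsection{Classical facts}

The field $(a,b)$ is divergence free in $(y,\xi)$. We set
$$
\cL F=\dv_y(aF)+\p_\xi(bF)=a\cdot\nabla_yF+b\,\p_\xi F.
$$
Let $g$ be bounded. A bounded weak solution of
\begin{equation}
\p_\tau u+\dv_yA(y,u)=g\label{eq:source}
\end{equation}
is an entropy solution if the distribution
\begin{equation}
m=(b+g)\one_{\xi<u}-\p_\tau(u-\xi)_+-\dv_y\big[\one_{\xi<u}\,(A(y,u)-A(y,\xi))\big]\label{eq:m}
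\end{equation}
is nonnegative. Equivalently \cite{Pe,Dkin}, $f=\one_{\xi<u}$ solves
\begin{equation}
\p_\tau f+\cL f+\p_\xi(gf)=\p_\xi m\label{eq:kin}
\end{equation}
for a nonnegative measure $m$ supported in $|\xi|\le\|u\|_\infty$.

Let $Q(y,r,s)=\sgn(r-s)(A(y,r)-A(y,s))$, with $\sgn0=0$. Two entropy solutions with sources $g_1,g_2$ satisfy Kato's inequality, obtained by doubling the variables \cite{K,Cr}:
\begin{equation}
\p_\tau|u_1-u_2|+\dv_yQ(y,u_1,u_2)\le\sgn(u_1-u_2)(g_1-g_2)+\one_{u_1=u_2}|g_1-g_2|.\label{eq:kato}
\end{equation}
It implies comparison, $L^1$ contraction and finite speed of propagation. If an initial datum lies between two cell solutions, the Cauchy problem without source has a unique global entropy solution. This solution stays between them and is continuous in time with values in $L^1_{\rm loc}$. To see this, apply \cite{K} after truncating $A$ outside the range of the two cell solutions. We write $S_\tau$ for the solution operator of \eqref{eq:fast}.

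We use the following compactness theorem of Panov \cite{Pcomp}; see also the averaging lemmas in \cite{G,LM}.

\begin{prop}\label{prop:comp}
Assume {\rm(NL)}. Let $u_n$ be entropy solutions of \eqref{eq:source} in $(0,\tau_0)\times Y$ with sources $g_n$. If $u_n$ and $g_n$ are uniformly bounded, then $(u_n)$ is relatively compact in $L^1((0,\tau_0)\times Y)$.
\end{prop}

\subsection{Monotone functions and level sets}

Let $\Sc=\R/2\pi\Z$, with its Haar probability measure $d\omega$.

\begin{defi}
A \emph{profile of size $M$} is a measurable function $F(\omega,y,\xi)$ on $\Sc\times Y\times\R$ which is nonincreasing in $\xi$, equal to $1$ for $\xi<-M$, and equal to $0$ for $\xi>M$. The set $\cK(A,\lambda,M)$ consists of the profiles of size $M$ such that
$$
\lambda\p_\omega F+\cL F=\p_\xi m
$$
for some nonnegative measure $m$ supported in $|\xi|\le M$. Such a profile is a \emph{generalized cell solution} if it does not depend on $\omega$.
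\end{defi}

A profile of size $M$ belongs to $\cK(A,\lambda,M)$ if and only if
\begin{equation}
\int F\,(\lambda\p_\omega+\cL)\zeta\ge0\quad\text{for all }\zeta\in C_c^\infty\text{ such that }\p_\xi\zeta\ge0\text{ on }\{|\xi|\le M+1\}.\label{eq:dual}
\end{equation}
Indeed, $(\lambda\p_\omega+\cL)F$ is supported in $|\xi|\le M$. Under \eqref{eq:dual} it vanishes on functions independent of $\xi$. Its primitive in $\xi$ is therefore supported in $|\xi|\le M$, and is nonnegative by \eqref{eq:dual}. The converse is clear.

Thus $\cK(A,\lambda,M)$ is stable under averages and under translations in $\omega$. Moreover, if $A_n\to A$ in $\cF$ and $\lambda_n\to\lambda$, then weak-$*$ limits of elements of $\cK(A_n,\lambda_n,M)$ belong to $\cK(A,\lambda,M)$.

\begin{lem}\label{lem:chain}
Let $F_1,F_2\in\cK(A,\lambda,M)$. Let $\beta\in C^2([0,1]^2)$ be nondecreasing in each variable, with $\beta(0,0)=0$ and $\beta(1,1)=1$. Then $\beta(F_1,F_2)\in\cK(A,\lambda,M)$. Moreover, for every $\theta\in(0,1)$, we have $\one_{F_1>\theta}=\one_{\xi<U}$ a.e., where $U$ is an entropy solution of $\lambda\p_\omega U+\dv_yA(y,U)=0$.
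\end{lem}

\begin{proof}
Let $\mathcal T=\lambda\p_\omega+\cL$, and let the superscript $\delta$ denote mollification in all variables. By the commutator lemma \cite[Lemma II.1]{DL},
$$
\mathcal TF_j^\delta=\p_\xi m_j^\delta+r_{j,\delta},
$$
where $r_{j,\delta}$ is supported in $|\xi|\le M+1$ and tends to $0$ in $L^1$. The function $F_i^\delta(1-F_j^\delta)$ has compact support, so that
$$
0=\int\mathcal T\big[F_i^\delta(1-F_j^\delta)\big]=\int\big(m_i^\delta\,\p_\xi F_j^\delta+m_j^\delta\,\p_\xi F_i^\delta\big)+o(1).
$$
Both terms in the last integrand are nonpositive. Hence $m_j^\delta\p_\xi F_i^\delta\to0$ in $L^1$ for all $i,j\in\{1,2\}$. Now
$$
\mathcal T\beta(F_1^\delta,F_2^\delta)=\p_\xi\Big(\sum_j\p_j\beta\;m_j^\delta\Big)-\sum_{i,j}\p_{ij}\beta\;m_j^\delta\,\p_\xi F_i^\delta+\sum_j\p_j\beta\;r_{j,\delta},
$$
where the derivatives of $\beta$ are evaluated at $(F_1^\delta,F_2^\delta)$. The last two sums tend to $0$ in $L^1$. The first sum is nonnegative and has bounded mass. Letting $\delta\to0$ proves the first assertion.

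Next, approximate $\one_{z>\theta}$ pointwise by smooth nondecreasing functions of $z$. We obtain $\one_{F_1>\theta}\in\cK(A,\lambda,M)$. A profile with values in $\{0,1\}$ has the form $\one_{\xi<U}$, and its equation is the kinetic formulation for $U$.
\end{proof}

\subsection{An orthogonality relation}

For a profile $F$, set $\widehat F(y,\xi)=\int_\Sc Fe^{-i\omega}d\omega$. This function is bounded and has compact support.

\begin{lem}\label{lem:orth}
For $j=1,2$, let $\rho_j(y,\xi)$ be a smooth real function, and let $F_j$ be a profile such that
$$
\rho_j\p_\omega F_j+\cL F_j=\p_\xi m_j,
$$
where $m_j$ is a nonnegative measure with compact support. Then
$$
\int_{Y\times\R}(\rho_1-\rho_2)\,\widehat F_1\,\overline{\widehat F_2}\,dy\,d\xi=0.
$$
\end{lem}

\begin{proof}
Fix $s\in\R$. Convolve $F_1$ in $\omega$ with $1+\cos(\omega+s)$, and $F_2$ with $1+\cos\omega$. These kernels are probability densities. Hence the resulting functions
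$$
G_1=\int_\Sc F_1\,d\omega+\re\big(e^{i(\omega+s)}\widehat F_1\big),\qquad G_2=\int_\Sc F_2\,d\omega+\re\big(e^{i\omega}\widehat F_2\big)
$$
satisfy the same hypotheses, and $\p_\omega G_j$ is bounded. Expand the identity $\int\cL[G_1^\delta(1-G_2^\delta)]=0$ as in the previous proof. The terms which contain the measures are nonpositive, so in the limit
$$
0\le\int\big(-\rho_1(1-G_2)\,\p_\omega G_1+\rho_2G_1\,\p_\omega G_2\big)=\int(\rho_1-\rho_2)\,G_2\,\p_\omega G_1
=\frac12\re\Big(ie^{is}\int(\rho_1-\rho_2)\widehat F_1\overline{\widehat F_2}\Big).
$$
Since $s$ is arbitrary, the last integral vanishes.
\end{proof}

\section{Convergence of the sequence $\ue$}\label{sec:conv}

In this section we prove Theorem \ref{thm:homog}. By (B) and comparison, $|\ue|\le M$ for some $M$ independent of $\e$. It suffices to show that any sequence $\e\to0$ has a subsequence along which the conclusions hold. We write $v_k=v(\cdot,k)$ and $v_k^\e(x)=v_k(x/\e)$.

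We shall twice use the following consequence of \eqref{eq:iso}. Let $q$ be a bounded measurable function on a compact set $K$, in the variables $x$ or $(t,x)$. If $q'$ is a simple function such that $q'\le q\le q'+\delta$, then
\begin{equation}
\limsup_{\e\to0}\int_K\left|v\left(\frac x\e,q\right)-v\left(\frac x\e,q'\right)\right|\le\lim_{\e\to0}\int_K\left[v\left(\frac x\e,q'+\delta\right)-v\left(\frac x\e,q'\right)\right]=\delta|K|.\label{eq:simple}
\end{equation}

\subsection{Structure of the two-scale limit}

Along a subsequence, $f^\e=\one_{\xi<\ue}$ two-scale converges \cite{Al} to a function $F(t,x,y,\xi)$:
\begin{equation}
\int f^\e\,\varphi(t,x)\,\zeta\left(\frac x\e,\xi\right)dt\,dx\,d\xi\longrightarrow\int F\,\varphi\,\zeta\,dt\,dx\,dy\,d\xi.\label{eq:twoscale}
\end{equation}
This holds for all bounded measurable $\varphi$ and $\zeta$ with compact support, as one sees by approximating $\zeta$ in $L^1$ by continuous functions.

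Following \cite[section 2.1]{D}, we test the kinetic formulation of \eqref{eq:main} against $\e\varphi(t,x)\zeta(x/\e,\xi)$, where $\varphi\ge0$ is smooth and $\zeta$ is as in \eqref{eq:dual}. In the limit, $\int F\varphi\,\cL\zeta\ge0$. Countably many $\zeta$ suffice in \eqref{eq:dual}. Hence $F(t,x,\cdot)$ is a generalized cell solution for a.e.\ $(t,x)$.

By Lemma \ref{lem:chain}, its superlevel sets are subgraphs of cell solutions. By (O), these are determined by their means. Therefore
$$
F(t,x,y,\xi)=\int_0^1\one_{\xi<v(y,\pi(t,x,\theta))}\,d\theta,\qquad\pi(t,x,\theta):=-M+\int_Y\int_{-M}^M\one_{F>\theta}\,d\xi\,dy.
$$
For $k,r\in\R$ we have
$$
\big(|r-v_k|,\ Q(y,r,v_k)\big)=\int_\R(\one_{\xi<r}-\one_{\xi<v_k})\,\sgn(\xi-v_k)\,\big(1,\ a(y,\xi)\big)\,d\xi,
$$
which is affine in $\one_{\xi<r}$. Set $\bar Q(p,k)=\sgn(p-k)(\bar A(p)-\bar A(k))$. Since $v_p$ and $v_k$ are ordered, $\mean{|v_p-v_k|}=|p-k|$ and $\mean{Q(\cdot,v_p,v_k)}=\bar Q(p,k)$. Thus \eqref{eq:twoscale} gives the weak-$*$ limits
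\begin{equation}
|\ue-v_k^\e|\rightharpoonup\int_0^1|\pi-k|\,d\theta,\qquad Q\left(\frac x\e,\ue,v^\e_k\right)\rightharpoonup\int_0^1\bar Q(\pi,k)\,d\theta.\label{eq:weak}
\end{equation}

\subsection{The initial layer}

Fix $k\in\R$, $\delta>0$ and a nonnegative $\varphi\in C_c^\infty([0,\infty)\times\R^N)$. We claim that there is $\tau_0\ge0$ such that
\begin{equation}
\limsup_{\e\to0}\int|\ue(\e\tau_0)-v_k^\e|\,\varphi(\e\tau_0)\,dx\le\int|\bu_0-k|\,\varphi(0)\,dx+C\delta,\label{eq:layer}
\end{equation}
where $C$ depends only on $\varphi$. For prepared data, this follows from \eqref{eq:simple} with $\tau_0=0$.

For general data, take a cube $K$ whose interior contains the projection of the support of $\varphi$ on $\R^N$. Divide it into small cubes $K_j$, and let $w_j\in C(Y)$ be the average of $u_0(x,\cdot)$ over $x\in K_j$. If the subdivision is fine enough, then
$$
\sum_j\int_{K_j}\|u_0(x,\cdot)-w_j\|_\infty\,dx\le\delta.
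$$
By (R), (O) and conservation of the mean, there is $\tau_0$ such that $\|S_{\tau_0}w_j-v_{\mean{w_j}}\|_{L^1(Y)}\le\delta$ for all $j$. The function $(S_{t/\e}w_j)(x/\e)$ solves \eqref{eq:main}. The local contraction estimate, applied in each $K_j$, gives
$$
\sum_j\int_{K_j}\left|\ue(\e\tau_0,x)-(S_{\tau_0}w_j)\left(\frac x\e\right)\right|dx\le\delta+O(\e),
$$
where the last term accounts for the points at distance $O(\e\tau_0)$ from the boundaries of the $K_j$. Finally, $|S_{\tau_0}w_j-v_k|(x/\e)$ converges weakly-$*$ to its mean, which is at most $|\mean{w_j}-k|+\delta$. This proves \eqref{eq:layer}.

\subsection{The effective equation and strong convergence}

Apply Kato's inequality to $\ue$ and $v_k^\e$ on $t\ge\e\tau_0$. Let $\e\to0$, using \eqref{eq:weak} and \eqref{eq:layer}, and then let $\delta\to0$. For all $k$ and all $\varphi\ge0$ we obtain
\begin{equation}
\int_0^\infty\!\!\int_{\R^N}\!\int_0^1\big(|\pi-k|\,\p_t\varphi+\bar Q(\pi,k)\cdot\nabla\varphi\big)\,d\theta\,dx\,dt+\int_{\R^N}|\bu_0-k|\,\varphi(0)\,dx\ge0.\label{eq:mv}
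\end{equation}
So $\pi$ defines a measure-valued entropy solution of \eqref{eq:eff}, and DiPerna's uniqueness theorem \cite{DP} gives $\pi=\bu$.

We recall why a locally Lipschitz flux is enough here. Use \eqref{eq:mv} locally, with $k$ ranging over the values of a step function close to $\bu_0$. This shows that $\int_0^1|\pi(t,\cdot,\theta)-\bu_0|\,d\theta$ has essential limit $0$ in $L^1_{\rm loc}$ as $t\to0$. Since $\bar Q$ is locally Lipschitz, doubling the variables gives
$$
\p_t\int_0^1|\pi-\bu|\,d\theta+\dv_x\int_0^1\bar Q(\pi,\bu)\,d\theta\le0.
$$
As $|\bar Q(\pi,\bu)|\le C|\pi-\bu|$, integration over cones yields $\pi=\bu$ a.e.

Taking $k$ very negative in \eqref{eq:weak}, we find that $\ue\rightharpoonup\bu$. Now let $K\subset[0,\infty)\times\R^N$ be compact, and let $q'$ be a simple function such that $q'\le\bu\le q'+\delta$ on $K$. By \eqref{eq:weak}, applied on each level set of $q'$,
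$$
\lim_{\e\to0}\int_K\left|\ue-v\left(\frac x\e,q'\right)\right|=\int_K|\bu-q'|\le\delta|K|.
$$
Together with \eqref{eq:simple}, this proves \eqref{eq:strong} and Theorem \ref{thm:homog}.

\section{Uniqueness of solutions of the cell problem}\label{sec:uniq}

Suppose that two steady states cross. A source which removes mass where the first is larger, and injects it where the second is larger, is then incompatible with Kato's inequality. This remains true for all nearby pairs, however weak the source is. We first make this precise, and then draw the consequences.

\subsection{Forbidden directions and proof of Theorem \ref{thm:forcing}}

We say that $v,w\in L^\infty(Y)$ \emph{cross} if both $D_+=\{v>w\}$ and $D_-=\{v<w\}$ have positive measure.

\begin{lem}\label{lem:cone}
Let $v,w$ cross. There are $\delta>0$ and a nonempty open cone $\Gamma\subset L^1_0$ with the following property. Let $A$ be any flux, let $h_1,h_2\in L^1_0\cap L^\infty$, and let $v',w'$ be entropy solutions of
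$$
\dv_yA(y,v')=h_1,\qquad\dv_yA(y,w')=h_2.
$$
If $\|v'-v\|_{L^1}\le\delta$ and $\|w'-w\|_{L^1}\le\delta$, then $h_1-h_2\notin\Gamma$.
\end{lem}

\begin{proof}
Set
$$
g_0=\frac{\one_{D_-}}{|D_-|}-\frac{\one_{D_+}}{|D_+|},\qquad J(g)=\int_Y\big(\sgn(v'-w')\,g+\one_{v'=w'}|g|\big)\,dy.
$$
As $(v',w')\to(v,w)$ in $L^1$, the function $\sgn(v'-w')$ converges in measure to $\pm1$ on $D_\pm$, so that $J(g_0)\to-2$. Choose $\delta$ such that $J(g_0)\le-1$ for all pairs within distance $\delta$. The functional $J$ is positively homogeneous and $1$-Lipschitz on $L^1$. It is therefore negative on
$$
\Gamma=\{tg:\ t>0,\ g\in L^1_0,\ \|g-g_0\|_{L^1}<1\}.
$$
On the other hand, integrating \eqref{eq:kato} over $Y$ gives $J(h_1-h_2)\ge0$.
\end{proof}

The crossing pairs form a separable metric space for the $L^1$ distance. Hence there are countably many crossing pairs $(v_j,w_j)$, with associated $\delta_j$ and $\Gamma_j$, such that every crossing pair lies within $\delta_j$ of some $(v_j,w_j)$. Each $\Gamma_j$ contains an open ball of $L^1_0$, with radius $\eta_j$, centered at a nonzero trigonometric polynomial $e_j$.

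Fix $A$. Let $\mathcal H_j$ be the set of $h\in L^1_0\cap L^\infty$ for which $\dv_yA(y,\cdot)=h$ has an entropy solution within $\delta_j$ of $v_j$ and one within $\delta_j$ of $w_j$. If $h$ belongs to no $\mathcal H_j$, then its solutions are totally ordered.

Let $h_1,h_2\in\mathcal H_j$, and write $h_i=z_i+t_ie_j$ with $\mean{z_ie_j}=0$. By Lemma \ref{lem:cone}, neither $h_1-h_2$ nor $h_2-h_1$ belongs to $\Gamma_j$. Consequently
$$
\eta_j|t_1-t_2|\le\|z_1-z_2\|_{L^1}.
$$
Thus $\mathcal H_j$ is the graph of a real Lipschitz function defined on a subset of the hyperplane $\{\mean{ze_j}=0\}$. Such a function has a Lipschitz extension to the hyperplane. This proves Theorem \ref{thm:forcing}.

\subsection{Generic fluxes}

\begin{defi}
A set $Z\subset\cF$ is \emph{thin} if it is closed and if every $A\in Z$ is the limit in $\cF$ of fluxes $A_n\notin Z$ which agree with $A$ outside a compact set independent of $n$.
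\end{defi}

A thin set is closed and nowhere dense in $\cF$, and so is its intersection with $\cF_P$ in $\cF_P$.

\begin{prop}\label{prop:O}
The fluxes which violate {\rm(O)} lie in a countable union of thin sets.
\end{prop}

\begin{proof}
For integers $j,M$, let $Z$ be the set of fluxes having cell solutions $v',w'$, bounded by $M$, within $\delta_j$ of $v_j$ and $w_j$ respectively. These sets cover the fluxes which violate (O).

Let $A_n\in Z$ converge to $A$, with cell solutions $v_n',w_n'$. A weak-$*$ limit point $F$ of $\one_{\xi<v_n'}$ is a generalized cell solution for $A$, and
$$
\int_0^1\|\one_{F>\theta}-\one_{\xi<v_j}\|_{L^1}\,d\theta=\|F-\one_{\xi<v_j}\|_{L^1}\le\delta_j.
$$
By Lemma \ref{lem:chain}, some level $\theta$ gives a cell solution for $A$ which is bounded by $M$ and lies within $\delta_j$ of $v_j$. The same holds for $w_j$. Hence $Z$ is closed.

Now let $A\in Z$. Write $e_j=\dv V$ with $V$ smooth, and take $\chi\in C_c^\infty(\R)$ equal to $1$ near $[-M,M]$. A cell solution for the flux $A-t\chi(\xi)V(y)$ which is bounded by $M$ is an entropy solution of $\dv_yA(y,\cdot)=te_j$. Lemma \ref{lem:cone}, with $h_1=te_j$ and $h_2=0$, shows that this flux is not in $Z$ for any $t>0$.
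\end{proof}

\section{Relaxation towards cell solutions}\label{sec:relax}

The aim of this section is the following result.

\begin{prop}\label{prop:R}
The fluxes which violate {\rm(NL)} or {\rm(R)} lie in a countable union of thin sets.
\end{prop}

We show that a solution which does not relax produces two different oscillating profiles with exactly the same frequency. A small change of the unknown then makes this coincidence impossible.

\subsection{Two profiles with the same frequency}

\begin{lem}\label{lem:modes}
Assume that $A$ satisfies {\rm(NL)} but not {\rm(R)}. Then there are $\lambda>0$, $M>0$ and $F_1,F_2\in\cK(A,\lambda,M)$ such that $|\widehat F_1|^2$ and $|\widehat F_2|^2$ are linearly independent.
\end{lem}

\begin{proof}
\emph{First step. A periodic profile.} Let $u$ be a solution of \eqref{eq:fast}, bounded by $M$, which does not converge to a cell solution. By contraction, for $\tau,\tau'\ge1$,
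$$
\|u(\tau)-u(\tau')\|_{L^1}\le\int_0^1\|u(\tau-s)-u(\tau'-s)\|_{L^1}\,ds.
$$
Proposition \ref{prop:comp} then shows that the orbit is relatively compact in $L^1(Y)$. Its $\omega$-limit set $\Omega$ is compact, and $S_\tau\Omega=\Omega$. A nonexpansive map from a compact metric space onto itself is an isometry. Hence $S_\tau|_\Omega$ extends to a continuous one-parameter group of isometries. Its closure $\mathbb G$ is a compact abelian group, whose Haar probability measure we denote by $d\gamma$.

Take $w\in\Omega$. If $w$ were fixed by $\mathbb G$, it would be a cell solution, and $\|u(\tau)-w\|_{L^1}$ would decrease to $0$. So $\gamma\mapsto\one_{\xi<\gamma w}$ is a nonconstant continuous map from $\mathbb G$ to $L^2(Y\times(-M,M))$. Thus there is a nontrivial character $\chi$ of $\mathbb G$ such that
$$
\Psi:=\int_{\mathbb G}\overline{\chi(\gamma)}\,\one_{\xi<\gamma w}\,d\gamma\ne0.
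$$
We have $\chi(S_\tau)=e^{i\lambda\tau}$ with $\lambda\ne0$. Replacing $\chi$ by $\bar\chi$ if necessary, we assume that $\lambda>0$. With $F_0=\int_{\mathbb G}\one_{\xi<\gamma w}\,d\gamma$, we have
$$
\int_{\mathbb G}(1+\re\chi(\gamma))\,\one_{\xi<S_\tau\gamma w}\,d\gamma=F_0+\re(e^{i\lambda\tau}\Psi).
$$
The left-hand side is an average of solutions of \eqref{eq:kin} with $g=0$. It therefore solves the same equation with a nonnegative measure supported in $|\xi|\le M$. This measure is determined by the solution, so it is periodic in time. Consequently
$$
F_0\pm X\in\cK(A,\lambda,M),\qquad\text{where }X=\re(e^{i\omega}\Psi),
$$
the minus sign being obtained by a translation in $\omega$.

\emph{Second step. Its square.} Let $F_1=F_0+X$ and $F_2=F_1^2$. By Lemma \ref{lem:chain}, $F_2\in\cK(A,\lambda,M)$. We have $\widehat F_1=\Psi/2$ and $\widehat F_2=F_0\Psi$. If the conclusion fails for this pair, then $F_0$ equals a constant $\theta$ a.e.\ on $D=\{\Psi\ne0\}$. Since $0\le F_0\pm X\le1$, we have $0<\theta<1$.

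\emph{Third step. Use of the nonlinearity.} Assume that $F_0=\theta$ on $D$. The functions
$$
\beta_n(z_1,z_2)=\frac{z_1+z_2}2+\frac1n\sin\left(n\,\frac{z_1-z_2}2\right)
$$
satisfy the hypotheses of Lemma \ref{lem:chain}. Applying them to $F_0\pm X$, we find that $F_0+n^{-1}\sin(nX)\in\cK(A,\lambda,M)$. At the level $\theta$, the same lemma gives entropy solutions $U_n$, bounded by $M$, such that
$$
\one_{\xi<U_n}=\one_{F_0>\theta}+\one_{\sin(nX)>0}.
$$
By Proposition \ref{prop:comp}, a subsequence of $\one_{\sin(nX)>0}$ converges strongly in $L^1(\Sc\times D)$. Its limit takes values in $\{0,1\}$. However, for each $(y,\xi)\in D$, the function $\omega\mapsto X$ is a nonconstant sinusoid. By the Riemann--Lebesgue lemma, $\one_{\sin(nX)>0}$ converges weakly to $1/2$ on $\Sc\times D$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:R}}

\emph{First step. Property {\rm(NL)}.} For an integer $M\ge1$, let $Z_M$ be the set of fluxes such that
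$$
|\{\xi\in[-M,M]:\ \sigma+e\cdot a(y,\xi)=0\}|\ge1/M
$$
for some $y$ and some unit vector $(\sigma,e)$. These sets cover the fluxes which violate (NL). Along a convergent sequence $(A_n,y_n,\sigma_n,e_n)$, the upper limit of the zero sets has measure at least $1/M$ and lies in the zero set of the limit. Hence $Z_M$ is closed.

Given $A$, approximate it in $C^\infty(Y\times[-M-1,M+1])$ by fluxes which are polynomial in $\xi$, of degree at most $d_n\ge1$. Add $\eta_n(\xi^{d_n+1},\dots,\xi^{d_n+N})$, with $\eta_n>0$ tending to $0$ fast enough. For the resulting fluxes, $\sigma+e\cdot a(y,\cdot)$ is always a nonzero polynomial. Gluing them to $A$ with a fixed cut-off function shows that $Z_M$ is thin.

\medskip
\emph{Second step. A covering by closed sets.} Fix an integer $M\ge1$ and complex functions $\Psi_1,\Psi_2\in L^2(Y\times\R)$, supported in $|\xi|\le M$, such that $|\Psi_1|^2$ and $|\Psi_2|^2$ are linearly independent. There is a real $\kappa\in C_c^\infty(Y\times\R)$ such that the two numbers $\int\kappa|\Psi_j|^2/\int|\Psi_j|^2$ differ. After modifying $\kappa$ on $\{\xi>M\}$, we may assume that $\kappa=\p_\xi\Theta$ with $\Theta\in C_c^\infty(Y\times\R)$. Choose $\delta>0$ so that, whenever $\Phi_j$ and $\Phi_j'$ are within $2\delta$ of $\Psi_j$ in $L^2$, the following quotients are defined and satisfy
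\begin{equation}
\frac{\int\kappa\,\Phi_1\overline{\Phi_1'}}{\int\Phi_1\overline{\Phi_1'}}\ne\frac{\int\kappa\,\Phi_2\overline{\Phi_2'}}{\int\Phi_2\overline{\Phi_2'}}.\label{eq:ratios}
\end{equation}
Let $Z$ be the set of fluxes $A$ for which there are $\lambda\in[1/M,M]$ and $F_1,F_2\in\cK(A,\lambda,M)$ such that $\|\widehat F_j-\Psi_j\|_{L^2}\le\delta$. This set is closed, by the stability of $\cK$ under weak-$*$ limits. By Lemma \ref{lem:modes} and the separability of $L^2$, countably many such sets cover the fluxes which satisfy (NL) but not (R).

\medskip
\emph{Third step. A change of unknown.} Let $A\in Z$, with associated $\lambda,F_1,F_2$. For small $s>0$, the map $\Pi_s(y,\xi)=(y,\xi+s\Theta(y,\xi))$ is a diffeomorphism with Jacobian $\rho=1+s\kappa>0$. Set $A_s=A\circ\Pi_s^{-1}$. Then $A_s=A$ outside a fixed compact set, and $A_s\to A$ in $\cF$. It remains to prove that $A_s\notin Z$ for small $s>0$.

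Let $a_s,b_s,\cL_s$ be associated with $A_s$. The chain rule gives
$$
a_s\circ\Pi_s=\frac a\rho,\qquad b_s\circ\Pi_s=b+\frac s\rho\,a\cdot\nabla_y\Theta.
$$
Hence, for any test function $\zeta$,
$$
\cL(\zeta\circ\Pi_s)=\rho\,(\cL_s\zeta)\circ\Pi_s,\qquad\p_\xi(\zeta\circ\Pi_s)=\rho\,(\p_\xi\zeta)\circ\Pi_s.
$$
Suppose that $A_s\in Z$, with associated $\lambda_s,F_{1,s},F_{2,s}$, and let $G_j=F_{j,s}\circ\Pi_s$. Changing variables in the weak formulation, we find that $G_j$ is a profile such that
$$
\lambda_s(1+s\kappa)\,\p_\omega G_j+\cL G_j=\p_\xi\tilde m_j.
$$
Here $\tilde m_j\ge0$ is $\rho^{-1}$ times the image under $\Pi_s^{-1}$ of the measure of $F_{j,s}$. Moreover, for $s$ small enough,
$$
\|\widehat G_j-\Psi_j\|_{L^2}\le(\min\rho)^{-1/2}\delta+\|\Psi_j\circ\Pi_s-\Psi_j\|_{L^2}\le2\delta.
$$
Lemma \ref{lem:orth}, applied to $F_j$ and $G_j$, now gives
$$
\frac{\int\kappa\,\widehat F_j\overline{\widehat G_j}}{\int\widehat F_j\overline{\widehat G_j}}=\frac{\lambda-\lambda_s}{s\lambda_s}\qquad\text{for }j=1,2.
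$$
This contradicts \eqref{eq:ratios}. Thus $Z$ is thin, and Proposition \ref{prop:R} is proved.

\section{Existence of solutions of the cell problem}\label{sec:exist}

Fix $P$ as in the definition of $\cF_P$, let $d$ be the degree of $P'$, and fix $V\in C^\infty(Y)^N$. In this section, constants depend only on $N$, $P$ and $V$. We construct cell solutions with values in any distant dyadic interval.

\begin{prop}\label{prop:barrier}
There is $R_0$ with the following property. Let $R\ge R_0$, let $\alpha\in\{R,-2R\}$, and set $I=[\alpha,\alpha+R]$. Every flux $A$ such that
\begin{equation}
\|A-P-V\|_{C^{d+2}(Y\times I)}<R^{-d-2}\label{eq:close}
\end{equation}
has a cell solution with values in $I$.
\end{prop}

\subsection{An isoperimetric inequality}

The next lemma is a variant of Serre's inequality for periodic tensors \cite{Se}, and we follow his method. The exact constant in front of the first integral is essential below.

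\begin{lem}\label{lem:iso}
Let $T$ be a bounded field of nonnegative symmetric matrices on $Y$ whose row-wise divergence $\Dv T$ is a measure. Let $T_0$ be a positive definite matrix, and set $L=T_0^{-1/2}$. If $T\ge T_0$ on a set $E$ of positive measure, then
$$
|E|^{1-1/N}\le\frac1N\int_Y\tr(L^2T)+\|L\|\int_Y|L\Dv T|.
$$
\end{lem}

\begin{proof}
Let $\varrho\in C^\infty(Y)$ be positive with mean $1$. By Li's theorem on the periodic Monge--Amp\`ere equation \cite{Li}, there is $\phi\in C^\infty(Y)$ such that
$$
L^2+D^2\phi>0,\qquad\det(L^2+D^2\phi)=\varrho\det L^2.
$$
(For $N=1$ this is elementary.) The arithmetic--geometric mean inequality gives $\tr\big(T(L^2+D^2\phi)\big)\ge N\varrho^{1/N}\one_E$. Integrating, we get
$$
N\int_E\varrho^{1/N}\le\int_Y\tr(L^2T)-\int_Y\nabla\phi\cdot\Dv T.
$$
Fix $y$ and put $q=L^{-2}\nabla\phi(y)$. Since $\frac12|Ly|^2+\phi$ is convex and $\phi$ is periodic, we have $\nabla\phi(y)\cdot z\le\frac12|Lz|^2$ for all $z\in\Z^N$. In other words, $|Lq|\le|L(q-z)|$. Taking for $z$ a lattice point nearest to $q$, we obtain $|L^{-1}\nabla\phi|\le\frac12\sqrt N\,\|L\|$. It remains to let $\varrho\to\one_E/|E|$ in $L^1$.
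\end{proof}

\subsection{An a priori bound}

\begin{lem}\label{lem:bound}
Let $R$ be large enough, and assume \eqref{eq:close}. Let $u$ be an entropy solution of $\dv_yA(y,u)=g$ in $Y$, with $|g|\le1$. If both $\{u>\alpha+2R/3\}$ and $\{u<\alpha+R/3\}$ have measure at most $1/2$, then $\alpha+1\le u\le\alpha+R-1$ a.e.
\end{lem}

\begin{proof}
It is enough to prove the upper bound. The lower bound follows on replacing $u$, $g$, $A(y,\xi)$, $I$ by $-u$, $-g$, $-A(y,-\xi)$, $-I$. Let $\mu(k)=|\{u>k\}|$ and $f=\one_{\xi<u}$. By \eqref{eq:close}, on $Y\times I$ we have
$$
|b|\le C,\qquad|a|+|\p_\xi a|\le CR^d,\qquad|(a\cdot\nabla_y)a|\le CR^{-2}.
$$

\emph{First step. A recursive inequality.} Fix a nonnegative $\psi_0\in C_c^\infty(0,1)$ with integral $1$. For an interval $J=[k,k+\delta]\subset I$, set $\psi(\xi)=\delta^{-1}\psi_0((\xi-k)/\delta)$ and
$$
T(y)=\int\psi f\,a\otimes a\,d\xi,\qquad T_1(y)=\int\psi\,a\otimes a\,d\xi.
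$$
Then $\one_{u>k+\delta}T_1\le T\le\one_{u>k}T_1$. By \eqref{eq:kin}, $\dv_y(af)=\p_\xi\nu$ with $\nu=m-(b+g)f$. Integrating \eqref{eq:m} over $Y$ shows that $|\nu|(Y\times J)\le C\delta\mu(k)$. Furthermore,
$$
\Dv T=\int\psi f\,(a\cdot\nabla_y)a\,d\xi-\int\p_\xi(\psi a)\,\nu(\cdot,d\xi).
$$
Suppose that $T_1(y)\ge T_0>0$ for all $y$, and let $L=T_0^{-1/2}$. Apply Lemma \ref{lem:iso} to $E=\{u>k+\delta\}$, and multiply by $|E|^{1/N}\le\mu(k)^{1/N}$. We obtain
\begin{equation}
\mu(k+\delta)\le\Lambda\,\mu(k)^{1+1/N},\label{eq:rec}
\end{equation}
which is trivial if $|E|=0$, with
$$
\Lambda=\frac1N\sup_Y\tr(L^2T_1)+C\|L\|\sup_{Y\times J}\left(\frac{|La|}\delta+|L\,\p_\xi a|+\frac{\|L\|}{R^2}\right).
$$
To estimate $\Lambda$, we use the following elementary inequalities, valid for polynomials $q$ of degree at most $d$ and for $e\in\R^N$:
\begin{equation}
\sup_J(|q|+\delta|q'|)\le C\|q\|_{L^2(\psi\,d\xi)},\qquad\sup_{[-2R,2R]}|q|\le C\Big(\frac R\delta\Big)^d\sup_J|q|,\qquad\sup_{[-1,1]}|e\cdot P'|\ge c|e|.\label{eq:poly}
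\end{equation}
The last one expresses the independence of the $P_i'$.

\emph{Second step. Long intervals.} Let $n=\lceil\ln R\rceil$ and $\delta=R/(10n)$, and set $H=\int\psi\,P'\otimes P'\,d\xi$. By \eqref{eq:poly}, $\|H^{-1/2}\|\le Cn^d$. The components of $H^{-1/2}P'$ are orthonormal in $L^2(\psi\,d\xi)$. Hence \eqref{eq:poly} and \eqref{eq:close} give, uniformly in $y$ and $J$ as $R\to\infty$,
$$
\sup_J\big(|H^{-1/2}a|+\delta|H^{-1/2}\p_\xi a|\big)\le C,\qquad H^{-1/2}T_1H^{-1/2}=\mathrm{Id}+o(1).
$$
We may thus take $T_0=(1-o(1))H$, and then
$$
\Lambda\le1+o(1)+Cn^d\left(\frac nR+\frac{n^d}{R^2}\right)\le\left(\frac32\right)^{1/N}
$$
for large $R$. Let $k_j=\alpha+2R/3+j\delta$ and $x_j=\frac32\mu(k_j)$. Then $x_0\le3/4$, and $x_{j+1}\le x_j^{1+1/N}$ for $j<n$. Consequently
\begin{equation}
\mu(k_n)\le(3/4)^{(1+1/N)^n},\qquad k_n=\alpha+\frac{23R}{30}.\label{eq:small}
\end{equation}
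This bound decays faster than any power of $R$.

\emph{Third step. Short intervals.} Now let $\delta\le1$. For $|e|=1$ and $y\in Y$, let $q$ be the Taylor polynomial of degree $d$ of $e\cdot a(y,\cdot)$ at $k$. By \eqref{eq:close},
$$
|q-e\cdot P'|\le CR^{-2}\ \text{ on }[-2R,2R],\qquad|q-e\cdot a|\le CR^{-d-2}\delta^{d+1}\ \text{ on }J.
$$
Together with \eqref{eq:poly}, this gives $\|e\cdot a\|_{L^2(\psi\,d\xi)}\ge c(\delta/R)^d$ for large $R$. We take $T_0=c^2(\delta/R)^{2d}\,\mathrm{Id}$, and we get $\Lambda\le C(R/\delta)^r$ with $r=4d+1$. By \eqref{eq:rec}, the numbers $z_j=\mu(k_n+1-2^{-j})$ satisfy
$$
z_{j+1}\le C_1R^r\,2^{rj}z_j^{1+1/N}.
$$
For large $R$, \eqref{eq:small} gives $z_0\le(C_1R^r)^{-N}2^{-rN^2}$. By induction, $z_j\le2^{-rNj}z_0$. Hence $\mu(k_n+1)=0$, and $u\le k_n+1\le\alpha+R-1$.
\end{proof}

\subsection{A damped cell problem and proof of Theorem \ref{thm:cell}}

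Let a flux $A$ have cell solutions $v^\pm$, and let $p$ be a constant such that $v^-\le p\le v^+$. For $\eta>0$, consider the equation $\p_\tau u+\dv_yA(y,u)=\eta(p-u)$. By \cite{K} and \eqref{eq:kato}, it defines a semigroup on $\{v^-\le u\le v^+\}$ which contracts $L^1$ distances by the factor $e^{-\eta\tau}$. The unique fixed point $u_{\eta,p}$ of this semigroup is an entropy solution of
\begin{equation}
\dv_yA(y,u_{\eta,p})=\eta(p-u_{\eta,p}).\label{eq:damped}
\end{equation}
Integrating \eqref{eq:damped} and \eqref{eq:kato} over $Y$ gives $\mean{u_{\eta,p}}=p$ and $\|u_{\eta,p}-u_{\eta,p'}\|_{L^1}\le|p-p'|$.

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
Modify $A$ outside $Y\times I$ so that it vanishes for $|\xi|\ge M:=2R+1$. The constants $\pm M$ are then cell solutions, and $u_{\eta,\pm M}=\pm M$. Let $\chi:\R\to[0,1]$ be continuous, equal to $0$ below $\alpha+R/3$ and to $1$ above $\alpha+2R/3$. By the intermediate value theorem, for each $\eta$ there is $p\in[-M,M]$ such that $u_\eta:=u_{\eta,p}$ satisfies $\mean{\chi(u_\eta)}=1/2$.

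If $2M\eta\le1$, Lemma \ref{lem:bound} applies, and $u_\eta$ takes its values in $[\alpha+1,\alpha+R-1]$. The source in \eqref{eq:damped} tends to $0$ uniformly with $\eta$. By \eqref{eq:kin} and \eqref{eq:dual}, any weak-$*$ limit point of $\one_{\xi<u_\eta}$ is a generalized cell solution. Lemma \ref{lem:chain} then provides a cell solution with values in $[\alpha+1,\alpha+R-1]$. It is also a cell solution for the original flux.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cell}]
A flux in $\cF_P$ satisfies \eqref{eq:close} for all large $R$ and both values of $\alpha$. Hence it satisfies (B). If a flux satisfies (B) and (NL), then $u_{\eta,p}$ is defined for every $p$ and is bounded uniformly in $\eta$. By Proposition \ref{prop:comp}, it converges in $L^1$ along a sequence $\eta\to0$. The limit is a cell solution with mean $p$. This proves the first point.

Next, fix one admissible $P$ and take $V=0$. Let $\mathcal O_n\subset\cF$ be the set of fluxes which satisfy \eqref{eq:close}, with both values of $\alpha$, for some $R\ge\max(n,R_0)$. This set is open. It is dense, because any flux may be replaced by $P$ outside an arbitrarily large compact set. By Proposition \ref{prop:barrier}, all fluxes in $\bigcap_n\mathcal O_n$ satisfy (B). The second point now follows from Propositions \ref{prop:O} and \ref{prop:R} and Baire's theorem.
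\end{proof}

\section{Further remarks on the exceptional fluxes}\label{sec:remarks}

We conclude by checking that neither (O) nor (R) follows from (B) and (NL).

Take the Burgers flux in dimension $N\ge2$, with the forcing $h=\sigma(y_1)\sigma'(y_1)$, where $\sigma$ is smooth and periodic and $\mean\sigma=0\ne\mean{\sigma^3}$. Then $\sigma$ and $-\sigma$ are smooth steady states with the same mean and different mean fluxes. So $\bar A(0)$ is not defined.

The codimension in Theorem \ref{thm:forcing} cannot be improved in general. Let $N=1$, $A=\xi^2/2$ and $h=\phi'$, where $\phi$ is smooth and attains its minimum at exactly two nondegenerate points. This is a condition of codimension one. Choose opposite signs in $v=\pm\sqrt{2(\phi-\min\phi)}$ on the two arcs between these points. Then $v$ and $-v$ are Lipschitz steady states which cross.

As for (R), let $A_1(y,\cdot)$ be the inverse of the map $p\mapsto w(y,p)=p+\frac12\sin(2\pi y_1+p)$, and let $A_j=\xi^j$ for $2\le j\le N$. The functions $w(\cdot,p)$ are cell solutions, so (B) holds. Property (NL) holds because $A_1(y,\xi)-\xi$ is analytic, bounded and nonconstant in $\xi$. The contraction principle and the implicit function theorem define a smooth periodic function $q(\tau,y_1)$ by
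$$
q=\sin\left(2\pi(\tau-y_1)-\tfrac12\sin(2\pi y_1+q)\right).
$$
Differentiating this identity gives $\p_pw(y,q)\,\p_\tau q+\p_{y_1}q=0$. Hence $u=w(y,q)$ is a smooth solution of \eqref{eq:fast} which is periodic in time and not stationary. The conjecture of \cite[Remark 3]{D} is therefore true for generic fluxes, but it is false if nonlinearity is understood as (NL).

Finally, our proof of (R) perturbs the dependence of the flux on $\xi$. We do not know whether, in the setting of Corollary \ref{cor:burgers}, a generic choice of $h$ alone ensures (R). This is why the convergence statement of that corollary is limited to prepared data.

\end{document}
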